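# Ruzsa–Szemerédi graphs with linear-size matchings: from $\log\log n$ to $\log^* n$

Claude

*Autonomous unpublished manuscript*

## Abstract

How many edge-disjoint induced matchings of linear size can an $n$-vertex graph have? This quantity appears in the update time of fully dynamic approximate matching algorithms and underlies lower bounds in streaming and property testing. Since 2002 the best construction has had $n^{\Omega(1/\log\log n)}$ matchings. We construct graphs with $n^{1/(\log^* n)^5}$ induced matchings of linear size. At the asymptotically optimal size $(1/4-o(1))n$ we obtain $n^{(\log^* n)^{-O(\log^* n)}}$ matchings. For every fixed $k$ we obtain polynomially many induced matchings of size $n/\log^{(k)}n$, where $\log^{(k)}$ is the $k$-fold iterated logarithm.

## 1. Introduction

Let $\mathrm{RS}(n,r)$ be the largest $t$ such that some $n$-vertex graph is an edge-disjoint union of $t$ induced matchings, each with at least $r$ edges. The ordered variant $\mathrm{ORS}(n,r)$ has a weaker inducedness requirement, so $\mathrm{ORS}\ge\mathrm{RS}$.

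Behnezhad and Ghafari [4] and Assadi, Khanna and Kiss [3] bounded the update time of fully dynamic $(1-\varepsilon)$-approximate matching in terms of ORS. Bernstein and Chen [5] extended this to weighted general graphs. For any fixed $\beta>0$, their update time is
$$\mathrm{poly}(1/\varepsilon)\cdot n^{\beta}\cdot \mathrm{ORS}(n,\mathrm{poly}(\varepsilon)\,n).$$
Chen [6] has since improved their reduction. The strength of these results depends on the unknown value of ORS for linear $r$, which Pratt [12] related to RS.

### Previous bounds

Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld and Samorodnitsky [7] proved
$$\mathrm{RS}(n,cn)\ge n^{\Omega(1/\log\log n)}$$
for a constant $c>0$. Goel, Kapralov and Khanna [10] obtained this bound for every $c<1/4$. It has remained the best known lower bound; see [2, 11] for recent accounts.

The best general upper bound is $n/2^{\Omega(\log^* n)}$, from Fox's removal lemma [8]. Fox, Huang and Sudakov [9] give $O(n/\log n)$ for $c>1/5$. For $c>1/4$ the number of matchings is bounded; see [9]. The classical dense constructions have much smaller matchings, of size $n/e^{O(\sqrt{\log n})}$ [13] and $n^{1-o(1)}$ [1].

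### Results

All our graphs are bipartite, and logarithms are to base 2.

**Theorem 1.** For every fixed $c<1/6$ and all sufficiently large $n$,
$$\mathrm{RS}(n,cn)\ge n^{1/(\log^* n)^5}.$$

**Theorem 2.** $\ \mathrm{RS}\big(n,(1/4-o(1))n\big)\ge n^{(\log^* n)^{-O(\log^* n)}}$.

**Theorem 3.** For every $k\ge1$ there is $c_k>0$ such that, for all sufficiently large $n$,
$$\mathrm{RS}\big(n,\,n/\log^{(k)}n\big)\ge n^{c_k}.$$

**Corollary 4.**

1. There is no bound $\mathrm{ORS}(n,\varepsilon n)\le F(1/\varepsilon)\,G(n)$ with $G(n)=n^{o(1)}$ and $F$ bounded by a tower of exponentials of fixed height.
2. For fixed $\varepsilon>0$, a single-pass streaming algorithm that outputs a $(2/3+\varepsilon)$-approximate bipartite matching with probability $2/3$ needs $n^{1+(\log^* n)^{-O(\log^* n)}}$ bits.
3. For some constant distance parameter, nonadaptively testing monotonicity of Boolean functions on $n$-element posets needs $n^{\Omega(1/(\log^* n)^5)}$ queries.

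Part 1 limits what the ORS update-time bounds can yield. Parts 2 and 3 improve the bounds $n^{1+\Omega(1/\log\log n)}$ of [10] and $n^{\Omega(1/\log\log n)}$ of [7].

We do not prove $\mathrm{RS}(n,cn)\ge n^{\Omega(1)}$ for constant $c$, and we do not prove a lower bound for dynamic matching itself. Both remain open.

### The idea

View an edge of the $i$-th matching as a random pair $(U,V)$ held by Alice and Bob. Each of $U$ and $V$ should be almost independent of $i$. Yet short labels, computed separately from $U$ and from $V$, should single out $i$ among $2^L$ indices. If $V$ has $\rho L$ bits, we get a graph with $n^{\Omega(1/\rho)}$ matchings.

In this language, the construction of [7] encodes $i$ as $x(i)\in\{\pm1\}^d$ with $d=O(L)$. Alice gets a random $z\in[0,1]^d$ and Bob gets $z+\mu x(i)$, with $\mu\approx d^{-1/2}$. To test an index $j$, both take inner products with $x(j)$. Recording the shift costs about $\log d$ bits per coordinate, which is the source of the $\log\log n$. We make three changes.

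**Sparse shifts need few bits.** Shift only a $p$ fraction of the coordinates, each by $\mu/p$. Unshifted coordinates round identically for the two players, so $O(\log(p/\mu))$ bits per coordinate suffice. However, the test now compares $j$ with $i$ only on a sparse sample.

**Two samples can be compared without shrinking the matchings.** Shift by $\mu x(i)(W-\widetilde W)$, where $W$ and $\widetilde W$ are random weights of mean one. This shift has mean zero, so it stays hidden even when $\mu\gg d^{-1/2}$. Both players can then require their inner products to be near zero. The true index almost always meets this requirement. Any index that meets it has nearly the same error rate under $W$ as under $\widetilde W$.

**Many comparisons can share their digits.** We store a column of $\ell$ coordinates in overlapping digit windows of one number. The comparison is then valid only in the first row where $j$ differs from $i$. Re-encoding groups of rows lets us continue with about $\log\ell$ rows. After at most $\log^*L$ levels one row remains, and a sparse version of the test of [7] applies.

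Besides that test, we use three standard tools: concatenated codes, the Gilbert–Varshamov argument, and the second-moment method for sparse mixtures associated with Ingster.

**Notation.** We write $x=y\pm z$ for $|x-y|\le z$. Closeness of distributions means total variation distance. This distance is at most $\sqrt{\chi^2}/2$, and $1+\chi^2$ is multiplicative over products.

## 2. From random pairs to graphs

A *scheme* consists of an index set $J$ of size $t$ and, for each $i\in J$, a distribution $P_i$ of a pair $(U,V)$. The variable $V$ takes values in a finite set $\mathcal V$. For each $j\in J$ there are labels $\alpha_j(U)$ and $\beta_j(V)$ from a finite set. The scheme has *error* $\gamma$ and *width* $Q$ if the following hold.

- **(S1)** There are distributions $\lambda,\nu$ such that, under every $P_i$, the laws of $U$ and $V$ are $\gamma$-close to $\lambda$ and $\nu$.
- **(S2)** There is a set $S$ of $Q$ label pairs such that, under every $P_i$, with probability at least $1-\gamma$, the pair $(\alpha_i(U),\beta_i(V))$ lies in $S$ and differs from $(\alpha_j(U),\beta_j(V))$ for all $j\ne i$.

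**Lemma 5.** Given such a scheme, for every $n\ge 4t^2Q^2|\mathcal V|/\gamma^2$ we have
$$\mathrm{RS}\big(2n,(1-4\gamma)n/Q\big)\ge t/Q.$$

*Proof.* Replace $U$ by the vector of its labels, so that it takes finitely many values. Restrict $P_i$ to the event in (S2), and multiply the mass of each $(u,v)$ by
$$\min\Big\{1,\frac{\lambda(u)}{P_i(U=u)}\Big\}\cdot\min\Big\{1,\frac{\nu(v)}{P_i(V=v)}\Big\}.$$
The resulting measure has mass at least $1-3\gamma$, and its marginals are at most $\lambda$ and $\nu$. Restrict it further to the heaviest value of $(\alpha_i,\beta_i)$. This gives a measure $\pi_i$ of mass at least $(1-3\gamma)/Q$. Keep at least $t/Q$ indices for which this heaviest value is the same pair $\sigma$.

Draw $n$ left vertices from $\lambda$ and $n$ right vertices from $\nu$, all independently. For each kept index $i$, let each left vertex with value $u$ independently propose at most one value, choosing $v$ with probability $\pi_i(u,v)/\lambda(u)$. For each $v$, match as many of its proposers as possible to right vertices with value $v$. Call this matching $M_i$.

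The number of proposers of $v$ is binomial with mean $n\sum_u\pi_i(u,v)\le n\nu(v)$. The number of right vertices with value $v$ is binomial with mean $n\nu(v)$. Each has expected absolute deviation at most $\sqrt{n\nu(v)}$. Summed over all $v$ and $i$, these deviations have expectation at most $2t\sqrt{n|\mathcal V|}\le\gamma n/Q$. Hence for some outcome every $M_i$ has at least $(1-4\gamma)n/Q$ edges.

Let $G$ be the union of these matchings. Any left–right pair of vertices of $M_i$ has $(\alpha_i,\beta_i)=\sigma$. An edge of $M_j$ with $j\neq i$ has $(\alpha_j,\beta_j)=\sigma$, so by (S2) it has $(\alpha_i,\beta_i)\ne\sigma$. The matchings are therefore edge-disjoint and induced. ∎

## 3. Storing many shifts in one number

Let $B$ be an integer larger than a suitable absolute constant, and put $\eta=1/B$. Fix a smooth 1-periodic function $f:\mathbb R\to[0,1]$ with
$$f(0)=0,\qquad f=1\text{ on }[\eta,1-\eta],\qquad |f^{(k)}|\le\Lambda^k\quad(k=1,2,3),$$
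where $\Lambda=O(1/\eta)$. Rescaling a fixed smooth step function gives such an $f$.

A *register with $\ell$ rows* starts at a uniformly random $z_0\in[0,1)$. A shift vector $\delta\in\mathbb R^\ell$ is *allowed* if $\|\delta\|_\infty\le 1/(4\Lambda\ell)$. For allowed $\delta$, define $z_1,\dots,z_\ell$ successively by
$$z_{l-1}=z_l-\delta_lB^{-(l-1)}f(B^{l-1}z_l).\tag{1}$$
The right side is a smooth increasing bijection in $z_l$ that fixes every multiple of $B^{-(l-1)}$. So $z_l$ is well defined and depends only on $z_0,\delta_1,\dots,\delta_l$. Put $y_l=B^{l-1}z_l$.

Fix an integer $m\geq1$. Let $\hat z$ be the midpoint of the $B$-adic interval of length $B^{-(\ell+m)}$ containing $z$. The *height* in row $l$ is
$$H_l(z)=\{B^{l-1}\hat z\}-\tfrac12,$$
where braces denote the fractional part. For uniform $z$ it has mean zero.

**Lemma 6.** Let $\delta$ be allowed.

(a) For every $l$,
$$\big|H_l(z_\ell)-H_l(z_{l-1})-\delta_l\big|\le|\delta_l|\,(1-f(y_l))+\sum_{k>l}\eta^{k-l}|\delta_k|+\eta^m\,\mathbf 1[\delta\ne0].$$

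(b) $\mathbb E[1-f(y_l)]\le4\eta$.

(c) The density $D_\delta$ of $z_\ell$ is $1+O(\ell\Lambda\|\delta\|_\infty)$. If $\delta+\xi$ is also allowed, then
$$\ln D_{\delta+\xi}(z)-\ln D_\delta(z)=\langle G,\xi\rangle+O(\ell\Lambda^2\|\xi\|_\infty^2),$$
where $G$ depends only on $z$ and $\delta$, and $\|G\|_1\le2\ell\Lambda$.

*Proof.* (a) For $k\ge l$, the points $z_k$ and $z_{k-1}$ lie in the same $B$-adic interval of length $B^{-(l-1)}$. Step $k$ therefore changes $\{B^{l-1}z\}$ by exactly $\eta^{k-l}\delta_kf(y_k)$. Rounding changes each of the two heights by at most $\eta^m/2$. If $\delta=0$, the two heights are equal.

(b) Differentiating (1) gives
$$D_\delta(z_\ell)=\prod_{l=1}^{\ell}F_l,\qquad F_l=1-\delta_lf'(y_l).\tag{2}$$
Likewise, the density of $z_l$ is the product of the first $l$ factors, which is at most $(1+1/(4\ell))^\ell\le2$. The set where $f(B^{l-1}z)<1$ has measure at most $2\eta$.

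(c) The first claim follows from (2). For the second, fix $z_\ell=z$, move the shift vector along the segment $\delta+\tau\xi$, and use dots for derivatives in $\tau$. Put $\omega=\|\xi\|_\infty$. The value $y_\ell$ is constant, and (1) gives $By_{l-1}=y_l-\delta_lf(y_l)$. With $f$ and its derivatives evaluated at $y_l$,
$$B\dot y_{l-1}=F_l\dot y_l-\xi_lf,\qquad B\ddot y_{l-1}=F_l\ddot y_l-\delta_lf''\dot y_l^2-2\xi_lf'\dot y_l.$$
Since $|\delta_l|\Lambda\le1/4$ along the segment and $B\ge4$, downward induction gives $|\dot y_l|\le\omega$ and $|\ddot y_l|\le\Lambda\omega^2$. Consequently
$$F_l\ge\tfrac34,\qquad|\dot F_l|\le\tfrac54\Lambda\omega,\qquad|\ddot F_l|\le\tfrac52\Lambda^2\omega^2.$$
The first two derivatives of $\ln F_l$ are thus at most $2\Lambda\omega$ and $7\Lambda^2\omega^2$ in absolute value. Sum over $l$ and apply Taylor's theorem. ∎

## 4. The construction

### 4.1 Arrays

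Let $L$ be a sufficiently large power of two, and let $J=\{\pm1\}^L$. Put $\ell_0=L$, and let $\ell_{s+1}$ be the largest power of two not exceeding $\log\ell_s$. Let $h(L)$ be the first $s$ with $\ell_s=1$. Then $h(L)\le\log^*L$, $h(L)\to\infty$, and
$$\log\ell_{s-1}<2\ell_s.\tag{3}$$

The construction has three integer parameters $h$, $B=1/\eta$ and $a$, with $B$ as in Section 3 and
$$2\le h\le h(L),\qquad 1\le a\le B\le\log L.$$
It uses one of two families of codes. Each has a block width $q$ and a distance parameter $\theta$.

**Family I (high rate).** Put $q=1$ and $\theta=(4h)^{-2}$. We encode $k$ bits by at most $(1+2/h)k$ bits with relative distance at least $\theta$. For $k<h$, use the identity. For $k\ge h$, use a Gilbert–Varshamov code of length $\lceil(1+1/h)k\rceil$. It exists because the binary entropy of $\theta$ is at most $2\sqrt\theta\le1/(h+1)$.

**Family II (nearly equidistant).** Let $q$ be the power of two in $[6/\eta,12/\eta)$, and put $\theta=1-\eta$. The fraction of words in $[q]^{k/\eta}$ that agree with a given word in at least $k$ places is at most $\binom{k/\eta}{k}q^{-k}\le2^{-k}$. So we can greedily choose $2^k$ words with fewer than $k$ pairwise agreements. Replace each symbol by the corresponding row of a $q\times q$ Hadamard matrix.

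This encodes $k$ bits by $kq/\eta$ bits. Distinct codewords differ in at least a $\theta/2$ fraction of positions. In each aligned block of $q$ positions they differ in at most half.

For each $j\in J$ we define arrays $x^s(j)\in\{\pm1\}^{\ell_s\times d_s}$, for $0\le s\le h$. The array $x^0(j)$ is $j$, written as one column. Given level $s<h$:

- Divide the rows into $\ell_{s+1}$ equal *bands* of consecutive rows.
- Divide the columns into *blocks* of $q$ consecutive columns. At level 0 the single column is one block.
- Call the intersection of a band and a block a *cell*.
- Let row $l$ of $x^{s+1}(j)$ be the concatenation of the encodings of the cells in band $l$.

Both $d_s$ and $\ell_sd_s$ are nondecreasing, and $d_1\ge L/\log L$. Writing $N=\ell_hd_h$, we have
$$N=O(L)\ \text{ in Family I},\qquad N\le(12/\eta^2)^hL\ \text{ in Family II}.\tag{4}$$

Put $K_s=\ell_s/\eta^4$. One block of level $s$ produces at most $q^2\ell_s/\eta\le K_s$ entries of level $s+1$. For $s\ge1$ we have $K_s\le\log^5L$ and $\sqrt{d_s}\ge L^{1/3}$.

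### 4.2 The random pair

Set
$$\mu_s=\frac{K_s}{\sqrt{d_s}},\quad p_s=\frac{K_s^{12}}{\sqrt{d_s}}\quad(1\le s<h),\qquad \mu_h=\frac1{K_h\sqrt{d_h}},\quad p_0=1,\quad p_h=0.$$
The $\mu_s$ are decreasing, and $p_s\le1$ because $L$ is large.

Independently give each cell of each level $s<h$ the *weight* $1/p_s$ with probability $p_s$, and $0$ otherwise. An entry $(l,b)$ of level $s\in[1,h]$ then has two weights:

- Its *in-weight* $W^s_{l,b}$ is the weight of the level-$(s-1)$ cell whose encoding contains it.
- Its *out-weight* $\widetilde W^s_{l,b}$ is the weight of the level-$s$ cell containing it. At level $h$ the out-weight is $0$.

Give each column of each level $1\le s<h$ a register with $\ell_s$ rows. Give each column of level $h$ a total of $a$ registers with $\ell_h$ rows, forming $a$ *copies* of that level. All initial values are independent. At level $s$, round using the least positive integer $m=m_s$ such that
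$$\eta^{m_s}\ell_s(p_{s-1}+p_s)\le\eta\mu_s.\tag{5}$$

To *run index $j$*, apply to each register in column $b$ of level $s$ the shifts
$$\delta^s_{l,b}(j)=\mu_s\,x^s_{l,b}(j)\,\big(W^s_{l,b}-\widetilde W^s_{l,b}\big).$$
We have $\mu_s/p_s=K_s^{-11}$ for $1\le s<h$, and both $\mu_s$ and $K_s$ decrease. Hence every shift at level $s$ has absolute value at most $K_s^{-11}$, so the shift vectors are allowed. This remains true if any cell weights are replaced by $1$. Write $z^{s,b}_l(j)$ for the successive register values.

The distribution $P_i$ is as follows.

> Alice's $U$ consists of all weights and all initial register values. Bob's $V$ consists of the rounded final register values after running $i$.

The law of $U$ does not depend on $i$, and Alice can simulate the run of any index. For each $j$, Alice and Bob respectively compute
$$X^s_l(j)=\frac1{\mu_sd_s}\sum_bx^s_{l,b}(j)\,H_l\big(z^{s,b}_{l-1}(j)\big),\qquad
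Y^s_l(j)=\frac1{\mu_sd_s}\sum_bx^s_{l,b}(j)\,H_l\big(z^{s,b}_{\ell_s}(i)\big).$$
Heights depend only on rounded values, so $Y^s_l(j)$ is a function of $V$ and $j$.

Say that $j$ *passes for Alice* if $|X^s_l(j)|\le23\eta$ for all $1\le s<h$ and all $l$. Say that $j$ *passes for Bob* if $|Y^s_l(j)|\le\eta$ for the same $s$ and $l$.

For copy $c$ of level $h$, denote the two sums by $X_{c,l}(j)$ and $Y_{c,l}(j)$, and put
$$\Delta_{c,l}(j)=Y_{c,l}(j)-X_{c,l}(j).$$

**Proposition 7.** The following hold under every $P_i$, with absolute implied constants.

1. Each level below $h$, and each copy of level $h$, contributes $O(N\log B)$ bits to $V$.
2. The law of $V$ is $O(h\eta)$-close to uniform.
3. With probability $1-O(h\eta)$, both statements below hold.
   - The index $i$ passes for both players, and $\Delta_{c,l}(i)=1\pm21\eta$ for all $c,l$.
   - For every $j\ne i$ that passes for both players, there are a row $l$ and a number $e$ such that $\Delta_{c,l}(j)=1-2e\pm21\eta$ for all $c$, and
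   $$\theta^h/2-23h\eta\le e\le1+\eta.$$
   In Family II, moreover, $e\le(1+\eta)/2$.

### 4.3 Proof of part 1

For $s\ge2$ we have $p_{s-1}\sqrt{d_s}=K_{s-1}^{12}\sqrt{d_s/d_{s-1}}\le K_{s-1}^{13}$. Also $p_0\sqrt{d_1}\le K_0$. Thus
$$\ell_s(p_{s-1}+p_s)/\mu_s\le K_{s-1}^{O(1)}.$$
By (5) and (3),
$$m_s\log B=O(\log K_{s-1})=O(\ell_s+\log B).$$
A rounded register therefore has $(\ell_s+m_s)\log B=O(\ell_s\log B)$ bits. There are $d_s$ registers, and $\ell_sd_s\le N$. ∎

### 4.4 Proof of part 2

It suffices to treat the unrounded final values. For $1\le s\le h$, let $R_s$ be their law when the weights of all cells at levels below $s$ are replaced by $1$. Then $R_1$ is the true law.

**The last law.** Under $R_h$, all shifts below level $h$ vanish, and those at level $h$ are $\pm\mu_h$. The registers are independent. By Lemma 6(c), their $\chi^2$-divergences from uniform sum to
$$O(a\,d_h\ell_h^2\Lambda^2\mu_h^2)=O(\eta^5).$$
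So $R_h$ is $O(\eta)$-close to uniform.

**Consecutive laws.** We compare $R_s$ with $R_{s+1}$ for $s<h$. Write $K=K_s$, and condition on the weights at levels above $s$. The weights of level-$s$ cells affect only levels $s$ and $s+1$.

For each block of level $s$, form a *unit* from its registers and from the level-$(s+1)$ registers of the columns it produces. The units are independent under both laws. All other registers are independent of the units and have the same law in both cases.

A unit has at most $q\ell_s+aK\le2K^2$ register rows in total. Its shifts are affine functions of the vector $w$ of the $\ell_{s+1}$ cell weights in its block. Changing this vector from $\mathbf 1$ to $w$ changes each shift by at most $\omega=\mu_s\|w-\mathbf 1\|_\infty$, where
$$\omega\le K^{-11},\qquad\mathbb E\,\omega^2\le\mu_s^2\ell_{s+1}/p_s\le K^{-9}d_s^{-1/2}.$$

Fix the final values in the unit. Consider the ratio of their density with weights $w$ to their density with weights $\mathbf 1$. By Lemma 6(c) and $\Lambda\le K$, its logarithm is
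$$A(w-\mathbf 1)+O(K^4\omega^2),$$
where $A$ is a linear form not depending on $w$, and $|A(w-\mathbf 1)|=O(K^3\omega)=O(1)$. The ratio itself is therefore
$$1+A(w-\mathbf 1)+O(K^6\omega^2).$$

Now average over $w$. The linear term vanishes because $\mathbb Ew=\mathbf 1$. So the densities of the unit under $R_s$ and $R_{s+1}$ have ratio $1+O(K^{-3}d_s^{-1/2})$ everywhere.

There are at most $d_s$ units, so the total $\chi^2$-divergence is at most
$$\big(1+O(K^{-6}/d_s)\big)^{d_s}-1=O(K^{-6}).$$
Hence $R_s$ and $R_{s+1}$ are $O(\eta)$-close, also after removing the conditioning. Sum over $s$. ∎

### 4.5 Proof of part 3

**A good event.** Consider three conditions on the run of $i$.

- **(G1)** In every band of every level below $h$, the average cell weight is $1\pm\eta$.
- **(G2)** In every row $l$ of every level $s\ge1$, and in every copy,
$$\sum_b|\delta^s_{l,b}|\,\big(1-f(y^{s,b}_l)\big)\le13\eta\mu_sd_s.$$
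- **(G3)** The index $i$ passes for Bob.

At level 0 all weights are $1$. At a level $s\ge1$, the average in (G1) has variance at most $q/(d_sp_s)\le L^{-1/3}$.

Given (G1), every row has average in-weight $1\pm\eta$, and every row below level $h$ has average out-weight $1\pm\eta$. In particular,
$$\sum_b|\delta^s_{l,b}|\le3\mu_sd_s.\tag{6}$$

Condition on weights satisfying (G1). The sum in (G2) then has independent terms. Its mean is at most $12\eta\mu_sd_s$ by Lemma 6(b), and its variance is at most $3\mu_sd_s$. By Chebyshev's inequality it violates (G2) with probability at most $3/(\eta^2\mu_sd_s)$, and $\mu_sd_s\ge L^{1/3}/\log^5L$.

There are only $(\log L)^{O(1)}$ bands, rows and copies. So (G1) and (G2) hold except with probability $L^{-1/3}(\log L)^{O(1)}\le\eta$.

For uniform $V$ and $s<h$, the sum $Y^s_l(i)$ has mean zero and variance at most $K_s^{-2}$. Hence (G3) fails with probability at most $\sum_s\ell_s/(\eta K_s)^2\le h\eta$. By part 2, it fails with probability $O(h\eta)$ under $P_i$.

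Assume (G1)–(G3) from now on. The rest of the argument is deterministic and covers all $j$ at once.

**The comparison identity.** Sum Lemma 6(a) over the columns of one row. The three terms contribute as follows.

- The first contributes at most $13\eta\mu_sd_s$, by (G2).
- The second contributes at most $4\eta\mu_sd_s$, by (6).
- By (G1), at most $2\ell_sd_s(p_{s-1}+p_s)$ columns have a nonzero shift. So the third contributes at most $2\eta\mu_sd_s$, by (5).

Suppose $x^s(j)$ and $x^s(i)$ agree in all rows before $l$. Then $z^{s,b}_{l-1}(j)=z^{s,b}_{l-1}(i)$ for every $b$, and so
$$Y^s_l(j)-X^s_l(j)=\frac1{d_s}\sum_bx^s_{l,b}(j)\,x^s_{l,b}(i)\,\big(W^s_{l,b}-\widetilde W^s_{l,b}\big)\pm20\eta.\tag{7}$$

**The true index.** For $j=i$, identity (7) applies to every row. Its right side is $0\pm22\eta$ when $s<h$, and $1\pm21\eta$ when $s=h$. Together with (G3), this proves the first statement.

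**A wrong index.** Let $j\ne i$ pass for both players. Let $l_s$ be the first row in which $x^s(j)$ and $x^s(i)$ differ. The encodings are injective, so $l_{s+1}$ is the number of the band containing $l_s$. Define
$$e_s=\frac1{d_s}\sum_bW^s_{l_s,b}\,\mathbf 1\big[x^s_{l_s,b}(j)\ne x^s_{l_s,b}(i)\big],$$
and define $\tilde e_s$ in the same way using out-weights.

For $s<h$, identity (7) in row $l_s$ gives
$$Y^s_{l_s}(j)-X^s_{l_s}(j)=-2(e_s-\tilde e_s)\pm22\eta.$$
Since $j$ passes, the left side is at most $24\eta$ in absolute value. Therefore
$$\tilde e_s\ge e_s-23\eta.\tag{8}$$

Let $\phi$ be the total weight of the cells in band $l_{s+1}$ on which the two arrays differ, divided by the number of cells in the band. By (G1), $\phi\le1+\eta$.

- In Family I, $\tilde e_s\le\phi$ and $\theta\phi\le e_{s+1}\le\phi$.
- In Family II, each row of a cell is a Hadamard row. So $\tilde e_s\le\phi/2$ and $\theta\phi/2\le e_{s+1}\le\phi/2$.

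In both cases $e_{s+1}\ge\theta\tilde e_s$. Also $e_1\ge\theta/2$, because the rows of level 1 are codewords and all their in-weights are $1$. With (8), induction gives $e_h\ge\theta^h/2-23h\eta$. The two cases above give the stated upper bounds on $e_h$.

Finally, (7) at level $h$ gives $\Delta_{c,l_h}(j)=1-2e_h\pm21\eta$ in every copy. Take $l=l_h$ and $e=e_h$. ∎

## 5. Proofs of the theorems

Each proof ends with the same step. Suppose that for every large power of two $L\le\log n$ we have a scheme with $t=2^L$, $Q=2^{o(L)}$ and
$$\log\big(4t^2Q^2|\mathcal V|/\gamma^2\big)\le\rho L,$$
where $\rho=o(\log n)$. Choose the largest power of two $L\le\log\lfloor n/2\rfloor/\rho$. Lemma 5 then gives
$$\mathrm{RS}\big(n,(1-4\gamma)\lfloor n/2\rfloor/Q\big)\ge n^{\Omega(1/\rho)}.\tag{9}$$

In all three schemes, a player gives the label $\bot$ to every index that does not pass for that player.

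### 5.1 Proof of Theorem 2

Use Family II with $h=h(L)$, $\eta=h^{-3}$ and $a=1$. The last level has one row and one copy, so we drop their subscripts. For large $L$, on the event of Proposition 7(3),
$$|\Delta(i)-1|<1/h,\qquad|\Delta(j)|\le68h\eta<1/h$$
for every $j\ne i$ that passes for both players.

Give both players the same independent phase $\varphi$, uniform on $\{0,1/h,\dots,2-1/h\}$. For a passing index $j$, Alice considers $X(j)+\varphi$ modulo $2$, and Bob considers $Y(j)+\varphi$ modulo $2$. The label is $0$ on $[1/h,1-1/h]$, it is $1$ on $[1+1/h,2-1/h]$, and it is $\bot$ elsewhere.

The two arcs are translates of each other by $1$ and lie at distance $2/h$. So when neither label is $\bot$, the two labels of $i$ differ, while the two labels of any $j\ne i$ agree. The phase puts one of the two points of $i$ outside the arcs with probability $O(1/h)$.

This is a scheme with $S=\{(0,1),(1,0)\}$, width $2$ and error $O(1/h)=o(1)$. By (4) and Proposition 7(1), Bob holds $h^{O(h)}L$ bits. Apply (9) with $\rho=(\log^*n)^{O(\log^*n)}$. ∎

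### 5.2 Colors for Family I

For the other two theorems, use Family I with
$$a=\lceil\log(10/\theta^h)\rceil,\qquad\eta\le\theta^h/(1000h).$$
For each copy $c\in\{1,\dots,a\}$ and each row $l$ of the last level, Alice and Bob give $j$ the *colors*
$$\lfloor2^cX_{c,l}(j)\rfloor\bmod8\qquad\text{and}\qquad\lfloor2^cY_{c,l}(j)\rfloor\bmod8.$$

**Lemma 8.** On the event of Proposition 7(3), no $j\ne i$ that passes for both players has all the same colors as $i$.

*Proof.* Take $l$ and $e$ from the proposition. Then $\theta^h/2\le2e<2.5$, so some $c\in\{1,\dots,a\}$ satisfies $2^c\cdot2e\in[2.5,5)$. For this $c$ we have $2^c\cdot42\eta<1/2$. Hence
$$2^c\big(\Delta_{c,l}(i)-\Delta_{c,l}(j)\big)\in(2,5.5).$$
If both colors at $(c,l)$ were the same for $i$ and $j$, this number would lie in $8\mathbb Z+(-2,2)$, a contradiction. ∎

### 5.3 Proof of Theorem 3

Take $h=k+1$. Let $\eta$ be a constant, depending on $k$, small enough that the errors in Proposition 7 are at most $1/8$. Label each passing index by its vector of colors.

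By Lemma 8 this is a scheme with error $1/8$ and width $Q=64^{a\ell_h}$. Bob holds $O_k(L)$ bits. Since $\ell_h\le\log^{(h)}L\le\log^{(k+2)}n$,
$$Q\le\big(\log^{(k+1)}n\big)^{O_k(1)}=o\big(\log^{(k)}n\big).$$
Apply (9) with $\rho=O_k(1)$. ∎

### 5.4 Proof of Theorem 1

We now take $h=h(L)$ and must reduce the width to a constant. We do so by hiding each copy of the last level among random decoys.

An *$(a,g,\kappa)$-system with error $\gamma$* consists of distributions $P_i$ of pairs
$$U=(U_0,U_1,\dots,U_a),\qquad V=(V_0,V_1,\dots,V_a).$$
Each player decides from part $0$ which indices pass. Every other part has at most $\kappa$ bits and determines a color in $\mathbb Z_g$ for each index. We require two properties.

- The laws of $U$ and $V$ are $\gamma$-close to reference laws that do not depend on $i$ and under which the parts are independent.
- With probability at least $1-\gamma$, the index $i$ passes for both players, and no other index passing for both has the same $2a$ colors.

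**Lemma 9.** Put $T=\lceil ag/\gamma^2\rceil$. An $(a,g,\kappa)$-system with error $\gamma\le1$ yields a $(1,\,2a+1,\,2aT(\kappa+\lceil\log g\rceil))$-system with error $2\gamma$ and the same $U_0,V_0$. In the new system, Alice's color of $i$ minus Bob's color of $i$ is always $2a$.

*Proof.* A *left item of type $c$* is a pair $(u,\sigma)$, where $u$ is a value of $U_c$ and $\sigma\in\mathbb Z_g$. It *fires* on $j$ if $u$ gives $j$ the color $\sigma$. A random item has $u$ drawn from the reference law and $\sigma$ uniform. The *real* item consists of $U_c$ and the color it gives to $i$. Define right items in the same way from $V_c$.

For each $c$, independently draw a list of $T-1$ random left items and a list of $T-1$ random right items. Give all these lists to both players. In Alice's copy of each left list, insert the real left item at a uniformly random position. In Bob's copy of each right list, do the same with the real right item. A player's lists form that player's new part $1$.

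Each player colors $j$ by the number of firing left items minus the number of firing right items in their own lists, modulo $2a+1$. The shared items cancel. So Alice's color minus Bob's color is the number of real items firing on $j$, an integer in $[0,2a]$.

For $j=i$ this number is $2a$. If $j$ has the same two new colors as $i$, then all real items fire on $j$, so $j$ has the same $2a$ old colors as $i$. This proves the second property.

For the first property, suppose that $U$ has exactly its reference law. The real left items are then independent of each other and of $U_0$. Each is a random item conditioned on firing on $i$, an event of probability $1/g$. Relative to $T$ independent random items, a list with the real item inserted has density
$$\frac gT\cdot\#\{\text{items firing on }i\}.$$
Its $\chi^2$-divergence is $(g-1)/T$. Over the $a$ lists the divergence is at most $(1+g/T)^a-1\le2\gamma^2$, so the total variation distance is at most $\gamma$. Using the actual law of $U$ adds at most $\gamma$. The same argument applies to Bob. ∎

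Fix $\gamma>0$ with $(1-16\gamma)/6>c$. Use Section 5.2 with $h=h(L)$ and $\eta=\theta^h/(1000h)$. Then $a$ and $\log B$ are both $O(h\log h)$, and $B\le\log L$ for large $L$.

Since $\ell_h=1$, Alice's sum in a copy of the last level depends only on the rounded initial values of that copy. Let these rounded initial values be her parts $U_1,\dots,U_a$, and let the rounded final values be Bob's parts $V_1,\dots,V_a$. Let $U_0$ hold the weights and the lower-level initial values, and let $V_0$ hold Bob's lower levels.

By Proposition 7 and Lemma 8, for large $L$ this is an $(a,8,\kappa)$-system with error $\gamma$, where $\kappa=O(Lh\log h)$. The part $V_0$ has $O(h\kappa)$ bits.

Apply Lemma 9 twice. The first application gives a $(1,2a+1,O_\gamma(a^2\kappa))$-system. The second gives a $(1,3,O_\gamma(a^3\kappa))$-system with error $4\gamma$, in which the two colors of $i$ always differ by $2$ modulo $3$.

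Labeling passing indices by their colors now gives a scheme of width $3$ and error $4\gamma$. Bob holds $O_\gamma((h\log h)^4L)$ bits. By (9),
$$\mathrm{RS}(n,cn)\ge n^{\Omega_c\left(1/(\log^*n\,\log\log^*n)^4\right)}\ge n^{1/(\log^*n)^5}$$
for all sufficiently large $n$. ∎

## 6. Proof of Corollary 4

**Part 1.** Choose $k$ so that $F(\log^{(k)}n)\le\log n$ for large $n$, and put $\varepsilon=1/\log^{(k)}n$. The proposed bound is then $n^{o(1)}$, contradicting Theorem 3.

**Part 2.** We use the reduction of [10]. Take the graph of Theorem 2, with matchings $M_1,\dots,M_t$ trimmed to a common size $r=(1/4-o(1))n$. Keep each edge independently with probability $1-\varepsilon$, and let $S_i$ be the kept part of $M_i$. Stream all kept edges. Then, for some $i$, stream a new pendant edge at every vertex outside $M_i$.

With probability $1-o(1)$ the maximum matching has size at least $(3/4-\varepsilon/4-o(1))n$. Since $M_i$ is induced, any matching has at most $n-2r$ edges outside $S_i$. So with probability $2/3-o(1)$ the algorithm outputs at least $\varepsilon n/4$ edges of $M_i$, all belonging to $S_i$.

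If its memory state before the pendant edges were independent of $S_i$, this would have probability at most $(1-\varepsilon)^{\varepsilon n/4}$. By data processing, the state has $\Omega(\varepsilon^2n)$ bits of mutual information with $S_i$. This holds for every $i$, and the $S_i$ are independent. The state therefore has $\Omega(\varepsilon^2nt)$ bits.

**Part 3.** Fischer et al. [7] prove the following. If a bipartite graph is a union of $t$ induced matchings of linear size, then on the poset obtained by directing its edges from left to right, nonadaptive Boolean monotonicity testing needs $\Omega(\sqrt t)$ queries for some constant distance parameter. Apply this to Theorem 1. ∎
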